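\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[shortlabels]{enumitem}
\usepackage{fullpage}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}

\DeclareMathOperator{\tw}{tw}
\DeclareMathOperator{\rw}{rw}
\DeclareMathOperator{\bw}{bw}
\DeclareMathOperator{\mmw}{mmw}
\DeclareMathOperator{\KL}{KL}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\tr}{tr}
\newcommand{\E}{\mathbb{E}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\one}{\mathbf{1}}

\title{Limiting constants for the width of sparse random graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Do, Erde and Kang showed that the tree- and rank-width of $G\left(n,\frac{1+\epsilon}{n}\right)$ have order $\epsilon^3n$ when $\epsilon=o(1)$ and $\epsilon^3n\to\infty$, and asked whether leading constants exist. We prove that they do. We also prove that for every fixed $d>1$ the tree- and rank-width of $G\left(n,\frac dn\right)$, divided by $n$, converge. Both results come from a general limit theorem for optimisation problems in the configuration model, which needs no convexity assumption and gives a variational formula for the limit. It follows further that the minimum bisection density of random regular graphs converges, and that random regular graphs converge in the local-global sense.
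\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background and motivation}
The \emph{tree-width} $\tw(G)$ and the \emph{rank-width} $\rw(G)$ measure how hard it is to cut a graph $G$ recursively into small pieces. For tree-width the cost of a cut is a number of vertices, and for rank-width it is the rank of a matrix over $\mathbb F_2$. We study the first-order asymptotics of these parameters in the binomial random graph $G(n,p)$ above its phase transition.

Kloks \cite{Kloks} and Gao \cite{Gao} proved that with high probability (whp) $G\left(n,\frac dn\right)$ has linear tree-width once $d$ exceeds an explicit constant. Lee, Lee and Oum \cite{LLO} showed that both widths are linear for every $d>1$, and Perarnau and Serra \cite{PS} gave another proof for tree-width. The growth of the widths just above the critical window was found by Do, Erde and Kang.

\begin{theorem}[{\cite[Theorem 1.6]{DEK}}]\label{t:DEK}
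If $p=\frac{1+\epsilon}{n}$, where $\epsilon=o(1)$ and $\epsilon^3n\to\infty$, then whp both $\tw(G(n,p))$ and $\rw(G(n,p))$ are $\Theta(\epsilon^3n)$.
\end{theorem}

For small constant $\epsilon$ they gave lower bounds which are smaller than $\epsilon^3 n$ by powers of $\log\frac1\epsilon$, and asked whether this loss can be avoided for tree-width \cite[Question 5.1]{DEK}. They also asked whether the two widths in Theorem \ref{t:DEK} are asymptotic to constant multiples of $\epsilon^3n$, and what the constants are \cite[Question 5.2]{DEK}.

The difficulty in the second question is to show that the normalised expectations do not oscillate with $n$. The usual tool for this is the interpolation method, used by Bayati, Gamarnik and Tetali \cite{BGT} for independent sets and maximum cuts, and developed further in \cite{Salez,Huang,AL}. It requires the effect of adding an edge to satisfy a convexity condition, which fails when we look for \emph{small} balanced cuts. To our knowledge, convergence was open even for the minimum bisection of random regular graphs; see \cite{DMS} for its asymptotics at large degree. For Gaussian mean-field spin glasses, convergence without convexity was recently proved by Ho \cite{Ho}, using Gaussian methods different from those below.

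\subsection{Main results}
Our first result shows that the leading constants exist. We write $\bw$ for branch-width.

\begin{theorem}\label{t:weak}
There are constants $c_t,c_r>0$ such that if $p=\frac{1+\epsilon}{n}$, where $\epsilon=o(1)$ and $\epsilon^3n\to\infty$, then whp
\[
\tw(G(n,p))=(c_t+o(1))\epsilon^3n\qquad\text{and}\qquad \rw(G(n,p))=(c_r+o(1))\epsilon^3n.
\]
Moreover, if $G_m$ is a random cubic graph on $m$ vertices, then $\tw(G_m)/m\to\frac34c_t$ and $\bw(G_m)/m\to\frac34c_r$ in probability.
\end{theorem}

The second covers every constant average degree above the threshold.

\begin{theorem}\label{t:super}
For every $d>1$ there are constants $\tau(d),\rho(d)>0$ such that whp
\[
\tw\left(G\left(n,\tfrac dn\right)\right)=(\tau(d)+o(1))n\qquad\text{and}\qquad \rw\left(G\left(n,\tfrac dn\right)\right)=(\rho(d)+o(1))n.
\]
Furthermore, $\tau(1+\epsilon)/\epsilon^3\to c_t$ and $\rho(1+\epsilon)/\epsilon^3\to c_r$ as $\epsilon\downarrow0$.
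\end{theorem}

This answers Question 5.1 and the existence part of Question 5.2 of \cite{DEK}. We do not find the numerical values of the constants.

Both theorems are deduced from a general result. Fix an even integer $D\geq2$. A \emph{configuration} is a perfect matching $G$ of the set $[n]\times[D]$ of \emph{half-edges}, and $G(a)$ denotes the partner of $a$. The half-edge $(v,i)$ lies in the \emph{cell} $v$ at the \emph{port} $i$. For a colouring $x$ of the half-edges by a finite set $C$, let $\alpha_x$ be the empirical distribution of the vectors $x_v\in C^D$ seen at the cells, and let $\nu_{G,x}$ be the empirical distribution of the pairs $(x_a,x_{G(a)})$.

\begin{theorem}\label{t:general}
Let $\varphi$ be a Lipschitz function of a distribution on $C^D$ and a distribution on $C^2$. If $G$ is a uniformly random configuration, then
\[
\Phi(G):=\max_x\varphi(\alpha_x,\nu_{G,x})
\]
converges in probability as $n\to\infty$. The limit is the constant given by \eqref{e:formula} below.
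\end{theorem}

A sequence of bounded degree graphs converges \emph{locally-globally} if, for all $r$ and $k$, the set of empirical distributions of coloured $r$-balls arising from $k$-colourings of the vertices converges in the Hausdorff metric. Whether random regular graphs converge in this sense is a problem posed by Hatami, Lov\'asz and Szegedy \cite{HLS}; see also \cite{BS1,BBS}.

\begin{corollary}\label{c:lg}
For each $d\geq3$, a sequence of uniformly random $d$-regular graphs of increasing orders almost surely converges locally-globally, to a deterministic limit. The minimum bisection divided by the order almost surely converges to a constant.
\end{corollary}

\subsection{Techniques and outline of the paper}
To prove Theorem \ref{t:general} we must transfer a good colouring from one value of $n$ to all large $n$. We do this through a Markov chain on the infinite tree, to which we assign a \emph{rate} $\kappa$. There are three steps.

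First we refine a nearly optimal colouring and rewire a few edges, so that the local statistics become those of a Markov chain while the graph stays almost uniform in relative entropy. Secondly, we show that any random graph with these local statistics has relative entropy at least $(\kappa-o(1))n$, so that $\kappa$ is small. Thirdly, we show that for \emph{every} large $n$ the chain can be planted at a cost of about $\kappa n$ in relative entropy. Concentration then gives an almost equally good colouring of the uniform graph.

Several ingredients are borrowed. Markov approximations of processes on trees appear in work of Bowen \cite{Bowen} and of Bordenave and Caputo \cite{BC}, and our rewiring is in the spirit of Marton's coupling \cite{Marton}. The second step uses the star--edge entropy inequality \cite{Bowen,BS1}, which Backhausz and Szegedy \cite{BS2} applied to Gaussian-smoothed eigenvectors. We apply it to belief propagation messages, after showing that they are endogenous in the sense of Aldous and Bandyopadhyay \cite{AB}. The third step adapts the use of the Aizenman--Sims--Starr scheme \cite{ASS} in planted models by Coja-Oghlan, Krzakala, Perkins and Zdeborov\'a \cite{CKPZ}, and uses the pinning argument of Montanari \cite{Montanari}. Transferring properties from a planted model goes back at least to Achlioptas and Coja-Oghlan \cite{AC}. The closest earlier result we know is that of Backhausz, Bordenave and Szegedy \cite{BBS}, who give sufficient conditions of second moment type for a Markov chain to be realised on random regular graphs.

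Section \ref{s:pre} collects definitions and standard facts, and Section \ref{s:general} contains the proof of Theorem \ref{t:general}. In Section \ref{s:super} we express the widths as colouring problems and treat constant average degree. Section \ref{s:weak} deals with the weakly supercritical regime, and Section \ref{s:disc} with what remains open.

\subsection*{Notation}
Logarithms are natural. We write $H$ for entropy, $h$ for the binary entropy function, $I(\cdot\,;\cdot)$ for mutual information and $\KL(\cdot\|\cdot)$ for relative entropy, in which a random variable stands for its law. The uniform law on configurations with $n$ cells is $U_n$.

\section{Preliminaries}\label{s:pre}
A \emph{tree-decomposition} of $G$ assigns to each vertex a non-empty subtree of a tree $T$, so that adjacent vertices receive intersecting subtrees. The \emph{bag} at a node is the set of vertices whose subtrees contain it, and $\tw(G)+1$ is the least possible size of a largest bag.

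Let $f$ be a function on the bipartitions of a finite set $X$. Each edge of a tree with leaf set $X$ and all other degrees three gives a bipartition. The \emph{width} of $f$ is the minimum, over such trees, of the largest value of $f$ at an edge. We need three instances:
\begin{itemize}
\item for $\rw(G)$, we take $X=V(G)$ and $f$ is the $\mathbb F_2$-rank of the adjacency matrix between the two parts;
\item for the \emph{maximum matching width} $\mmw(G)$ of Vatshelle \cite{Vatshelle}, we take $X=V(G)$ and $f$ is the size of a largest matching between the two parts;
\item for $\bw(G)$, we take $X=E(G)$ and $f$ is the number of vertices meeting both parts.
\end{itemize}
The widths of a multigraph are those of its underlying simple graph. Adding an edge changes each of the four widths by at most two. By K\H{o}nig's theorem $\rw\leq\mmw$.

\begin{theorem}[Oum \cite{Oum}]\label{t:oum}
Every graph $G$ has $\rw(G)\leq\max\{1,\bw(G)\}$. The graph obtained by subdividing each edge of $G$ once has rank-width at least $\bw(G)-1$.
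\end{theorem}

The \emph{configuration model} with degrees $(d_i)$ is the multigraph given by a uniform perfect matching of half-edges, $d_i$ of which lie at vertex $i$. A \emph{switching} exchanges the partners in two edges.

\begin{lemma}\label{l:config}\leavevmode
\begin{enumerate}[(i)]
\item\label{i:conc} Let $G$ be a uniform perfect matching, or a union of independent uniform bijections between disjoint sets, with $m$ edges in total. If a switching changes $f$ by at most one, then $\E e^{\lambda(f(G)-\E f(G))}\leq e^{\lambda^2m/2}$ for all real $\lambda$.
\item\label{i:cycles} For fixed $D,\ell,\delta$, the $U_n$-probability of having $\delta n$ cycles of length at most $\ell$ is $e^{-\Omega(n\log n)}$.
\item\label{i:couple} Two configuration models whose sets of half-edges differ in $j$ elements can be coupled to differ in $O(j)$ edges.
\item\label{i:simple} If $\sum d_i\to\infty$ and $\sum d_i^2=O(\sum d_i)$, then the configuration model is simple with probability bounded away from zero.
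\end{enumerate}
\end{lemma}

These facts are standard. Part \ref{i:conc} is Azuma's inequality. Part \ref{i:cycles} holds because the expected number of sets of $j$ disjoint short cycles is at most $O(1)^j/j!$. For \ref{i:couple}, note that restricting a uniform matching to an even subset and matching the leftover half-edges uniformly gives a uniform matching. Part \ref{i:simple} is due to Janson \cite{Janson}.

We use the chain rule, the data processing inequality and the lower semicontinuity of $\KL$, together with the inequality
\begin{equation}\label{e:DV}
\E_Qf\leq\KL(Q\|P)+\log\E_Pe^f.
\end{equation}
By \eqref{e:DV} and Lemma \ref{l:config}\ref{i:cycles}, a random configuration with $\KL(G\|U_n)=O(n)$ whp has $o(n)$ cycles of each fixed length.

\section{Optimising over colourings: Proof of Theorem \ref{t:general}}\label{s:general}

\subsection{Models and their rates}
A \emph{model} $\m=(C,\alpha,\nu)$ consists of a finite set $C$, a distribution $\alpha$ on $C^D$ and a symmetric distribution $\nu$ on $C^2$. We require that the marginal $\mu$ of $\nu$ is everywhere positive and equals the average of the $D$ marginals of $\alpha$. Put
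\[
w(c,c')=\frac{\nu(c,c')}{\mu(c)\mu(c')}.
\]
The model is \emph{positive} if all entries of the matrix $w$ are positive.

The \emph{tree} of $\m$ is the following random coloured tree of cells. The root cell is coloured according to $\alpha$. Then, recursively and independently, each unmatched half-edge of colour $c$ is matched to port $i$ of a new cell with colours $y$ with probability $w(c,y_i)\alpha(y)/D$. A sequence of random coloured configurations \emph{follows} $\m$ if, for every $r$, the empirical distribution of its coloured $r$-balls, with ports, converges in probability to the law of the $r$-ball at the root of this tree.

To \emph{thin} a coloured tree or configuration with parameters $t,\theta\in(0,1)$, we keep each edge with probability $t$, the half-edges of the other edges becoming \emph{free}. We also give each cell $v$ the \emph{mark} $s_v=x_v$ with probability $\theta$, and $s_v=*$ otherwise. All these choices are independent. Let $\alpha^*=\alpha$, and let $\alpha^y$ be the point mass at $y\in C^D$.

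The \emph{branch} at a half-edge $a$ consists of its cell, at \emph{level} one, and everything reachable from that cell without using the edge at $a$. A \emph{random branch} is the branch at a uniformly random port of the root of the thinned tree. Let $\partial_k$ be the set of half-edges $b$ at level $k+1$ whose partner $\bar b$ is at level $k$. Given the first $k$ levels and the colours on $\partial_k$, the branches at $\partial_k$ are independent random branches conditioned on their root colours. The \emph{$k$-shape} records the first $k$ levels, with ports, marks and which half-edges are matched, but without colours. Given the $k$-shape and a distribution $\eta_b$ on $C$ for each $b\in\partial_k$, called a \emph{message}, we consider the distribution on colourings of the first $k$ levels which is proportional to
\begin{equation}\label{e:gibbs}
\prod_{\text{cells }v}\alpha^{s_v}(x_v)\prod_{\text{edges }ab}w(x_a,x_b)\prod_{b\in\partial_k}(w\eta_b)(x_{\bar b}).
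\end{equation}

Now let $\m$ be positive and let $\pi$ be a law on messages with mean $\mu$. Put $\pi_c(d\eta)=\eta(c)\pi(d\eta)/\mu(c)$. In the \emph{$k$th experiment} we generate the first $k$ levels of a random branch and the colours on $\partial_k$, and draw $\eta_b\sim\pi_{x_b}$ independently for $b\in\partial_k$. By Bayes' rule, \eqref{e:gibbs} is the conditional law of the colours given the $k$-shape and these messages.

We call $\pi$ a \emph{fixed point} if, in the first experiment, the marginal of \eqref{e:gibbs} at the root half-edge has law $\pi$. By Bayes' rule again, this marginal then has law $\pi_c$ given that the root half-edge has colour $c$. Let $\Xi_k$ be the expectation, in the $k$th experiment, of $\sum_uI(x_v;x_u)$. Here $v$ is the cell at level one, $u$ ranges over the cells at level $k$, and mutual information is computed under \eqref{e:gibbs}. A fixed point is \emph{stable} if $\sum_k\Xi_k<\infty$.

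Let $s$ be the mark and $S$ the set of matched ports of the root of the thinned tree. For $i\in S$ draw $\eta_i\sim\pi_{c_i}$ independently, where $c_i$ is the colour of the partner of port $i$. Separately, draw $(c,c')\sim\nu$ and $(\eta,\eta')\sim\pi_c\otimes\pi_{c'}$. Define
\[
B_{\rm cell}=\E\log\sum_{y\in C^D}\alpha^s(y)\prod_{i\in S}(w\eta_i)(y_i),\qquad B_{\rm edge}=\E\log\eta^{\mathsf T}w\eta'.
\]
The \emph{rate} of $\m$ is
\[
\kappa(\m)=\sup\left(B_{\rm cell}-\frac{tD}{2}B_{\rm edge}-\theta H(\alpha)\right),
\]
where the supremum is over all $t,\theta\in(0,1)$ and all stable fixed points for these parameters.

Let $\varphi$ and $C$ be as in Theorem \ref{t:general}. For a model $\m=(C',\alpha,\nu)$ and a map $f\colon C'\to C$, write $\varphi(f\m)$ for the value of $\varphi$ at the images of $\alpha$ and $\nu$. We will show that the limit in Theorem \ref{t:general} is
\begin{equation}\label{e:formula}
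\lim_{\delta\downarrow0}\Phi_\delta,\qquad\text{where}\quad\Phi_\delta=\sup\big\{\varphi(f\m)\colon \m=(C',\alpha,\nu)\text{ positive},\ \kappa(\m)\leq\delta,\ f\colon C'\to C\big\}.
\end{equation}
Put $\Phi^*=\limsup_n\E_{U_n}\Phi$. The three steps of the proof are as follows.

\begin{proposition}\label{p:rewire}
For every $\delta>0$ there are a positive model $\m$ and a map $f$ with $\varphi(f\m)\geq\Phi^*-\delta$ and, along an infinite sequence of values of $n$, random coloured configurations $(G_n,x_n)$ following $\m$ with $\KL(G_n\|U_n)\leq\delta n$.
\end{proposition}

\begin{proposition}\label{p:lower}
If $(G_n,x_n)$ follows a positive model $\m$ along an infinite sequence of values of $n$, then $\liminf\frac1n\KL(G_n\|U_n)\geq\kappa(\m)$.
\end{proposition}

\begin{proposition}\label{p:plant}
Let $\m=(C,\alpha,\nu)$ be a positive model and let $\delta\in(0,1)$. For all large $n$ there is a random coloured configuration $(G,x)$ with $\KL(G\|U_n)\leq(\kappa(\m)+\delta)n$, such that $\alpha_x\to\alpha$ and $\nu_{G,x}\to(1-\delta)\nu+\delta\mu\otimes\mu$ in probability.
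\end{proposition}

\begin{proof}[Proof of Theorem \ref{t:general}]
Propositions \ref{p:rewire} and \ref{p:lower} give $\Phi^*\leq\Phi_\delta+\delta$. A switching changes $n\Phi$ by $O(1)$. Hence, by Lemma \ref{l:config}\ref{i:conc} and \eqref{e:DV}, every random configuration $G$ satisfies
\[
\E\Phi(G)\leq\E_{U_n}\Phi+O\left(\sqrt{\KL(G\|U_n)/n}\right).
\]
Applying this to the configurations of Proposition \ref{p:plant} gives $\liminf\E_{U_n}\Phi\geq\Phi_\delta-O(\sqrt\delta)$, with a constant depending only on $D$ and $\varphi$. So $\E_{U_n}\Phi$ converges to \eqref{e:formula}, and Lemma \ref{l:config}\ref{i:conc} gives convergence in probability.
\end{proof}

\subsection{Rewiring: Proof of Proposition \ref{p:rewire}}
Pass to a sequence of values of $n$ along which $\E_{U_n}\Phi\to\Phi^*$. Draw $G\sim U_n$, and then draw $x$ with probability proportional to $\exp(\beta n\varphi(\alpha_x,\nu_{G,x}))$. Call the joint law $Q$. We fix $\beta$ so large that whp $\varphi(\alpha_x,\nu_{G,x})\geq\Phi^*-\delta/2$. There is a constant $L$ such that, for all $G,G',x$,
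\begin{equation}\label{e:lip}
|\log Q(G,x)-\log Q(G',x)|\leq L|G\setminus G'|.
\end{equation}
Orient the edges of $G$ uniformly at random, and let $o$ record which half-edges are tails and which are heads.

\medskip\noindent\emph{Refining the colouring.}
A \emph{probe} knows $x$, $o$ and an independent random seed $\xi$. In each round it names a set $A$ of half-edges, depending on this data and on earlier answers, and is told the set $G(A)$. Its \emph{transcript} $\omega$ consists of $x,o,\xi$ and the answers. If it names $A_1,\ldots,A_k$, we give the half-edge $a$ the colour
\[
\chi(a)=\big(o(a),\,(\one[a\in A_i])_{i\leq k},\,(\one[a\in G(A_i)])_{i\leq k}\big).
\]
Let $\bar c$ be obtained from such a colour $c$ by reversing the orientation and exchanging the two vectors. The configurations compatible with $\omega$ are exactly those which match each colour $c$ to $\bar c$.

Let $R$ be the law under which $(x,o,\xi)$ is distributed as before, but $G$ is then uniform among the matchings of tails to heads. The \emph{gain} of a probe is the relative entropy of its transcript under $Q$ with respect to $R$. It is at most $\KL(Q\|R)=I(G;x\mid o)\leq Dn\log|C|$. After passing to a subsequence, for each $k$ the supremum of the gains of $k$-round probes, divided by $n$, tends to a limit $g_k$. The sequence $(g_k)$ is bounded.

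Fix a small $\gamma>0$, and choose for each large $n$ a probe with gain at least $(\sup_kg_k-\gamma)n$, the number of rounds being independent of $n$. We may assume that its last queries are the colour classes of $x$, so that $x=f\circ\chi$ for a fixed map $f$. From now on $\omega$ and $\chi$ refer to this probe. By the chain rule, if $\omega'$ is the transcript of any extension by a bounded number of rounds, possibly using further randomness, then
\begin{equation}\label{e:gain}
\E_Q\KL\big(Q(\omega'\mid\omega)\,\|\,R(\omega'\mid\omega)\big)\leq(\gamma+o(1))n.
\end{equation}

\medskip\noindent\emph{The procedure.}
Fix integers $r$ and $T$. Give each tail an independent uniform \emph{time} in $[T]$, and give each head the time of its partner. A probe can learn all times in $T$ further rounds; let $\omega^+$ be the resulting transcript. Let $W_j$ be the set of half-edges of time $j$, let $m_j=|W_j|/2$, and let $\Omega_j$ be the set of matchings of $W_j$ which match each colour $c$ to $\bar c$. Then $G$ is a union of matchings $G_j\in\Omega_j$. We replace these, in order, by matchings $G'_j\in\Omega_j$, and we write $G'_{<j}=\bigcup_{i<j}G'_i$.

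The \emph{type} of $a\in W_j$ consists of its port and the $r$-ball around its cell in the universal cover of $G'_{<j}$, with the ports, colours $\chi$ and times of all half-edges. The \emph{profile} of a matching in $\Omega_j$ lists the number of its edges between each pair of types. Let $\Omega_j^*$ be the set of matchings with a most frequent profile, so that $|\Omega_j^*|\geq n^{-O(1)}|\Omega_j|$. For each pair of types at which $G_j$ exceeds this profile, delete the surplus number of edges, chosen uniformly. Then match the freed half-edges uniformly, subject to the result $G_j'$ lying in $\Omega_j^*$. This is possible because all profiles have the same marginals. Let $\Delta_j$ be the number of deleted edges, let $\Delta=\sum_j\Delta_j$, and let $G'=\bigcup_jG_j'$.

A probe can run this procedure in a bounded number of rounds. Indeed, it knows the new edges, and it can pass any bounded labelling across the retained edges by querying the label classes. So it can compute the types. It then queries the type classes, chooses the tails of the edges to be deleted, and finds the set of their heads with one more query.

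\medskip\noindent\emph{Few edges change.}
Under $R$, given $\omega^+$ and the first $j-1$ stages, $G_j$ is uniform on $\Omega_j$. The quantity $\Delta_j$ is half the $\ell_1$-distance between two profiles. It changes by at most two under a switching, and vanishes with probability at least $n^{-O(1)}$. By Lemma \ref{l:config}\ref{i:conc} its conditional mean is $O(\sqrt{m_j\log n})$, and the conditional mean of $\exp(c_0\Delta_j^2/m_j)$ is $n^{O(1)}$ for an absolute constant $c_0>0$. Since $\Delta^2\leq Dn\sum_j\Delta_j^2/m_j$, inequalities \eqref{e:DV} and \eqref{e:gain} give
\begin{equation}\label{e:cost}
\E_Q\Delta\leq\left(\sqrt{D\gamma/c_0}+o(1)\right)n.
\end{equation}
The constant here does not depend on $r$ or $T$.

\medskip\noindent\emph{The graph stays almost uniform.}
The random map $G_j\mapsto G_j'$ commutes with the type-preserving permutations of $W_j$, and these act transitively on $\Omega_j^*$. So it sends the uniform law on $\Omega_j$ to the uniform law on $\Omega_j^*$. By data processing, it lowers the entropy of any input law by at most $\log(|\Omega_j|/|\Omega_j^*|)=O(\log n)$. As $G'_{<j}$ is independent of $G_j$ given $(\omega^+,G_{<j})$, we obtain, under $Q$,
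\[
H(G'\mid\omega^+)\geq\sum_jH(G'_j\mid\omega^+,G_{<j},G'_{<j})\geq\sum_jH(G_j\mid\omega^+,G_{<j})-O(\log n)=H(G\mid\omega^+)-O(\log n).
\]
The configurations $G$ and $G'$ produce the same $\omega^+$ from $x$, $o$ and the seed of $\omega^+$. Adding the entropy of $\omega^+$ given these three to both sides shows that $H(G'\mid x,o)\geq H(G\mid x,o)-O(\log n)$. Also $H(o\mid G',x)\leq\frac{Dn}2\log2=H(o\mid G,x)$. Therefore $H(G',x)\geq H(G,x)-O(\log n)$, and by \eqref{e:lip}
\[
\KL(G'\|U_n)\leq\KL((G',x)\|Q)=-H(G',x)-\E\log Q(G',x)\leq L\,\E\Delta+O(\log n).
\]
By \eqref{e:cost} we can choose $\gamma$, independently of $r$ and $T$, so that this is at most $\delta n/4$ for large $n$.

\medskip\noindent\emph{The local statistics.}
Let $\m_\chi$ be the random model, on the colours used by $\chi$, with distributions $\alpha_\chi$ and $\nu_{G,\chi}$. If $\mu$ is its marginal, then $\nu_{G,\chi}(c,\bar c)=\mu(c)$, so $\m_\chi$ is determined by $\alpha_\chi$. A \emph{pattern} is a finite tree of cells of diameter at most $r$, with compatible ports, colours and times on all half-edges, whose edges have distinct times. Let $N(P)$ count the homomorphisms from a pattern $P$ to $G'$ which preserve all this data.

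Whp $G$ has $o(n)$ loops, so for a single cell with colours $y$ we have $N(P)=n\alpha_\chi(y)T^{-D}+o(n)$. Otherwise, suppose that the latest edge of $P$ has time $j$ and colours $c,\bar c$, and splits $P$ into $P'$ and $P''$. The type of a half-edge of $W_j$ determines whether it can serve as the end of this edge in a copy of $P'$, or of $P''$. By Lemma \ref{l:config}\ref{i:conc}, a most frequent profile is within $o(n)$ of the mean profile on $\Omega_j$. Hence
\[
N(P)=\frac{N(P')N(P'')}{N_{c,j}}+o(n),
\]
where $N_{c,j}=Dn\mu(c)/T+o(n)$ is the number of half-edges with colour $c$ and time $j$. The function $uv/z$, with $0/0=0$, is Lipschitz on $0\leq u,v\leq z$. So by induction $N(P)/n$ is whp within $o(1)$ of the probability of $P$ in the tree of $\m_\chi$ with independent uniform times on its edges.

In that tree, the edges of the ball of radius $\lfloor r/2\rfloor$ have distinct times with probability $1-O_r(1/T)$. Also, whp $G'$ has $o(n)$ short cycles. Thus the empirical distribution of such balls in $(G',\chi)$ is whp within $O_r(1/T)+o(1)$ of their law in the tree.

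Now let $r$ and $T$ tend to infinity slowly with $n$, with $T$ large in terms of $r$. Since $\alpha_\chi$ takes $n^{O(1)}$ values, conditioning on it increases $\KL(G'\|U_n)$ by $O(\log n)$ on average. By Markov's inequality we can condition on a value for which the relative entropy is at most $\delta n$, the errors in the local statistics still tend to zero, and $\varphi(f\m_\chi)\geq\Phi^*-\delta/2$. Pass to a subsequence along which these values converge, and recolour the $o(n)$ half-edges whose colours have vanishing frequency. The resulting sequence follows a model $(C',\alpha,\nu_0)$.

Finally, delete each edge independently with a small probability $\gamma'$ and match the freed half-edges uniformly. This operation preserves $U_n$, so it does not increase the relative entropy. When a ball is explored, each freed half-edge is joined to an asymptotically uniform half-edge. So the result follows the positive model $(C',\alpha,(1-\gamma')\nu_0+\gamma'\mu\otimes\mu)$, where $\mu$ is the marginal of $\nu_0$. For small $\gamma'$ the value of $\varphi$ changes by at most $\delta/2$. \qed

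\subsection{An entropy inequality: Proof of Proposition \ref{p:lower}}
Fix $t,\theta$ and a stable fixed point $\pi$ of $\m=(C,\alpha,\nu)$, and put $q=|C|$. We first show that the messages can be computed from the colouring. We then write noisy copies of them on $G_n$, and bound the entropy of a graph which carries such labels.

\medskip\noindent\emph{Messages are functions of the branch.}
Say that $b$ \emph{feeds} $a$ if the partner of $b$ lies in the cell of $a$ and is not $a$. Let $\Psi_a$ be the map, given by \eqref{e:gibbs} with $k=1$, from the messages feeding $a$ to the marginal at $a$. Since $w$ is positive, $\Psi_a$ is smooth near the set of probability vectors. We extend it to arguments in $\mathbb R^q$, with bounded first and second derivatives.

As $\pi$ is a fixed point, the experiments are consistent. By Kolmogorov's theorem there is a random branch, with root $a$, carrying a message $\eta_b$ for $b=a$ and for all $b\in\bigcup_k\partial_k$, such that each $\eta_b$ is the image under $\Psi_b$ of the messages feeding $b$, and the first $k$ levels form the $k$th experiment.

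Changing one message $\eta_b$ with $b\in\partial_k$ multiplies \eqref{e:gibbs} by a function $g(x_{\bar b})$ which is bounded above and below by positive constants depending only on $w$. This changes $\eta_a(c)$ by $\operatorname{Cov}(\one[x_a=c],g)/\E g$, computed under \eqref{e:gibbs}. Likewise $\partial\eta_a(c)/\partial\eta_b(c')$ is the covariance of $\one[x_a=c]$ with $w(x_{\bar b},c')/(w\eta_b)(x_{\bar b})$. By Pinsker's inequality, the squares of both quantities are $O(I(x_a;x_{\bar b}))$, uniformly in $k$. This has two consequences.

First, by the Efron--Stein inequality, the expected conditional variance of $\eta_a$, given the first $k$ levels and the colours on $\partial_k$, is $O(\Xi_k)$, which tends to zero. So $\eta_a$ is a measurable function of the coloured, marked branch. Applying this function at every matched half-edge of the thinned tree gives messages which satisfy all the equations $\eta_a=\Psi_a(\eta)$.

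Secondly, let $J$ be the matrix of $q\times q$ blocks, indexed by matched half-edges, with $J_{ab}=\partial\Psi_a/\partial\eta_b$ if $b$ feeds $a$ and $J_{ab}=0$ otherwise. With $\|\cdot\|$ denoting the Hilbert--Schmidt norm,
\[
e_k:=\E\sum_b\|(J^k)_{ab}\|^2=O(\Xi_k).
\]
By stability, $\liminf_kke_k=0$.

\medskip\noindent\emph{Counting.}
Thin $(G_n,x_n)$, obtaining a partial matching $F$ with $M$ edges and marks $\mathbf s$. Suppose that the matched half-edges carry random labels $\mathbf y=(y_a)$ in $\mathbb Z^q$, and put $z_a=y_{F(a)}$. Each cell has data $(s,S,y,z)$, consisting of its mark, its set of matched ports, and the two labels at each of these ports. Suppose that the labels have bounded second moments, and that the empirical distribution of the cell data converges in probability to a fixed law. Below, $(s,S,y,z)$ has this law, and $a$ denotes a uniformly random matched half-edge, in the limit.

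The data of all cells have total entropy at most $nH(s,S,y,z)+o(n)$. Given these data, $F$ matches half-edges with labels $(y,z)$ to half-edges with labels $(z,y)$. Counting such matchings by Stirling's formula gives
\begin{align*}
H(F)+nh(\theta)+H(\mathbf y\mid F,\mathbf s)&\leq H(F,\mathbf s,\mathbf y)\\
&\leq nH(s,S,y,z)+\E\log(2M-1)!!-\tfrac{tDn}{2}H(y_a,z_a)+o(n).
\end{align*}
(For the count, first merge all but finitely many labels, which can only increase the number of matchings, and then let the number of labels grow.) Comparing $F$ with a thinned uniform configuration gives
\[
\KL(G_n\|U_n)\geq-H(F)+\E\log(2M-1)!!+Dn\,h(t)-o(n).
\]
Let $P_y$ be the common law of $y_a$ and $z_a$. Let $V=tDH(P_y)-H(z\mid s,S)$, which is the conditional relative entropy of $z$, given $(s,S)$, with respect to $P_y^{\otimes S}$. Let $H_0$ be the entropy of $y_a$ given the port of $a$ and the data $(s,S,z)$ of its cell. Then
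\[
H(s,S,y,z)\leq h(\theta)+\theta H(\alpha)+Dh(t)+tDH(P_y)-V+tDH_0
\]
and $H(y_a,z_a)=2H(P_y)-I(y_a;z_a)$. Together these give
\begin{equation}\label{e:count}
\frac{\KL(G_n\|U_n)}n\geq V-\frac{tD}2I(y_a;z_a)-\theta H(\alpha)+\left(\frac{H(\mathbf y\mid F,\mathbf s)}n-tDH_0\right)-o(1).
\end{equation}

\medskip\noindent\emph{The labels.}
Fix $k\geq2$, a large $\Lambda$ and a small $\sigma>0$. Give each matched half-edge $a$ independent standard Gaussian vectors $\zeta_a,\zeta_a'\in\mathbb R^q$. On the thinned tree put
\begin{equation}\label{e:labels}
A=\mathrm{Id}+J+\cdots+J^{k-1},\qquad u=A\zeta+\zeta'/k,\qquad y_a=\lfloor\eta_a/\sigma+\Lambda u_a\rfloor.
\end{equation}
On $F$ we use the same formulae, but replace $\eta_a$, also in the definition of $J$, by its conditional expectation given the first $r$ levels of the branch. These levels are read in the universal cover of $F$, and we use an arbitrary fixed message if they have probability zero in the tree.

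The labels on $F$ are local functions and $(G_n,x_n)$ follows $\m$, so \eqref{e:count} applies. As $r\to\infty$, the limiting law of the cell data converges to the law given by \eqref{e:labels}. Since second moments stay bounded, its entropies converge as well. We take limits in the order $n\to\infty$, $r\to\infty$, $\sigma\to0$, $\Lambda\to\infty$, and finally $k\to\infty$ along a sequence with $ke_k\to0$. It remains to estimate the terms of \eqref{e:count}.

As $\sigma\to0$ we have $\sigma y_a\to\eta_a$. Given $(s,S)$, the messages at the partners of the ports in $S$ have density $\sum_y\alpha^s(y)\prod_{i\in S}(w\eta_i)(y_i)$ with respect to $\pi^{\otimes S}$. Lower semicontinuity therefore gives $\liminf V\geq B_{\rm cell}$.

The label $y_a$ depends only on Gaussians in the branch at $a$ and on the pair $X_a$ consisting of the $k$-shape of that branch and its messages on $\partial_k$. The law of $x_a$ given $X_a$ is $\eta_a$. If $b$ is the partner of $a$, then $X_a$ and $X_b$ are generated independently from the colours $(x_a,x_b)\sim\nu$. So their joint density with respect to the product of their laws is $\eta_a^{\mathsf T}w\eta_b$. Thus $I(y_a;z_a)\leq I(X_a;X_b)=B_{\rm edge}$.

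Next we bound $H_0$. The vector $\Psi_a(\sigma\mathbf y)/\sigma$ is determined by the data on which $H_0$ is conditioned. By Taylor's theorem,
\[
y_a-\Psi_a(\sigma\mathbf y)/\sigma=\Lambda(u-Ju)_a+O(1)
\]
in $L^2$ as $\sigma\to0$, with a constant independent of $\Lambda$. Moreover $u-Ju=\zeta-J^k\zeta+(\zeta'-J\zeta')/k$, so $\E|(u-Ju)_a|^2=q+e_k+(q+e_1)/k^2$. Add a uniform point of $[0,1]^q$ to $y_a$, and recall that the Gaussian maximises differential entropy for a given second moment. We obtain
\begin{equation}\label{e:H0}
H_0\leq q\log\Lambda+\tfrac q2\log(2\pi e)+o(1),
\end{equation}
where $o(1)$ refers to the iterated limit, and $\pi$ in $2\pi e$ is the usual constant.

The entropy of the integer part of a random vector is at least the differential entropy of the vector. Conditioning also on $x_n$, we get
\begin{equation}\label{e:Hy}
H(\mathbf y\mid F,\mathbf s)\geq tDn\left(q\log\Lambda+\tfrac q2\log(2\pi e)\right)+\tfrac12\E\log\det(AA^{\mathsf T}+k^{-2}\mathrm{Id}),
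\end{equation}
where the matrices are now those on $F$. Let $g(\lambda)=1+\lambda+\cdots+\lambda^{k-1}$, and let $P$ be the Taylor polynomial of $\log g$ of degree $2k-1$. Then $P(0)=0$, and all Taylor coefficients of $\log g=\log(1-\lambda^k)-\log(1-\lambda)$ have modulus at most one. For every complex $\lambda$,
\[
\tfrac12\log\left(|g(\lambda)|^2+k^{-2}\right)\geq\operatorname{Re}P(\lambda)-48k|\lambda|^{2k}.
\]
Indeed, if $|\lambda|\leq1-\frac1k$ then $|\log g(\lambda)-P(\lambda)|\leq k|\lambda|^{2k}$. Otherwise $|\lambda|^{2k}\geq\frac1{16}$, so $|P(\lambda)|\leq32k|\lambda|^{2k}$, while the left side is at least $-\log k\geq-16k|\lambda|^{2k}$.

We sum this over the eigenvalues $\lambda$ of $J$. Weyl's inequalities between singular values and eigenvalues, and Schur's inequality $\sum|\lambda|^{2k}\leq\|J^k\|^2$, give
\[
\tfrac12\log\det(AA^{\mathsf T}+k^{-2}\mathrm{Id})\geq\sum_\lambda\tfrac12\log\left(|g(\lambda)|^2+k^{-2}\right)\geq\tr P(J)-48k\|J^k\|^2.
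\]
Only closed non-backtracking walks of length between $1$ and $2k-1$ contribute to $\tr P(J)$, so its expectation is $o(n)$. Also $\E\|J^k\|^2/(tDn)\to e_k$ as $n\to\infty$ and then $r\to\infty$. Since $ke_k\to0$, \eqref{e:H0} and \eqref{e:Hy} show that the bracket in \eqref{e:count} is at least $-o(1)$. Hence
\[
\liminf\tfrac1n\KL(G_n\|U_n)\geq B_{\rm cell}-\tfrac{tD}2B_{\rm edge}-\theta H(\alpha),
\]
and taking the supremum completes the proof. \qed

\subsection{Planting: Proof of Proposition \ref{p:plant}}
Put $t=1-\delta$, and let $\theta$ be uniform on $(0,\theta_0)$, where $\theta_0<1$ and $\theta_0H(\alpha)\leq\delta/2$. In this subsection a \emph{graph} $\Gamma$ consists of $\theta$, marks on the cells and a partial matching of the half-edges. Under the \emph{null law}, the matching keeps each edge of a uniform configuration with probability $t$. Independently, each mark is $*$ with probability $1-\theta$, and is otherwise drawn from $\alpha$.

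Under the \emph{planted law} $P_n$ on pairs $(\Gamma,x)$, the cells are coloured independently according to $\alpha$ and marked as in thinning. We then draw $M\sim\operatorname{Bin}(Dn/2,t)$ and add $M$ edges in turn. For each we draw $(c,c')\sim\nu$ and join uniformly random free half-edges of these two colours. We condition on never running out of a colour, an event of probability $1-e^{-\Omega(n)}$.

Let $N_c$ count the half-edges of colour $c$, let $M_c$ count the matched ones, and write $(N)_j$ for the falling factorial. Up to a normalising factor $1+e^{-\Omega(n)}$, the planted law is the null law of $\Gamma$ multiplied by
\[
W(\Gamma,x)=\prod_v\alpha^{s_v}(x_v)\prod_{ab\in\Gamma}\nu(x_a,x_b)\cdot\frac{(Dn)_{2M}}{\prod_c(N_c)_{M_c}}.
\]
Put $Z(\Gamma)=\sum_xW(\Gamma,x)$, and let $\langle\cdot\rangle_\Gamma$ be the distribution proportional to $W(\Gamma,\cdot)$, which is the planted law of $x$ given $\Gamma$. The relative entropy of the planted graph with respect to the null graph is
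\[
K_n=\E_{P_n}\log Z(\Gamma)+o(1).
\]
We will show that
\begin{equation}\label{e:incr}
\limsup_{n\to\infty}(K_{n+1}-K_n)\leq\kappa(\m)+\theta_0H(\alpha).
\end{equation}
This suffices. Forgetting $\theta$ and the marks and matching the free half-edges uniformly turns the null law into $U_n$. It turns $P_n$ into a coloured configuration with the required statistics and with relative entropy at most $K_n$.

\medskip\noindent\emph{Pinning.}
For fixed $j\geq0$ and any cells $v,u_1,\ldots,u_j$,
\begin{equation}\label{e:pin}
\E\sum_uI_\Gamma(x_v;x_u\mid x_{u_1},\ldots,x_{u_j})\leq\frac{D\log|C|}{\theta_0},
\end{equation}
where $I_\Gamma$ is computed under $\langle\cdot\rangle_\Gamma$. To see this, let $f(\theta)$ be the entropy of $x_v$ given the matching, the marks and the $x_{u_i}$. Then $-f'(\theta)$ is the sum over $u$ of the mutual information of $x_v$ and $x_u$, given this data without the mark at $u$. Revealing that mark multiplies the term by $1-\theta$. Integrating over $\theta$ gives \eqref{e:pin}.

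\medskip\noindent\emph{Local changes.}
Call a colouring \emph{balanced} if, for each $c$, the numbers $N_c$ and $M_c$ are within $O(n^{2/3})$ of $Dn\mu(c)$ and $tDn\mu(c)$ respectively. Under $P_n$ this fails with probability $n^{-\omega(1)}$. To \emph{attach a gadget} at free half-edges $b_1,\ldots,b_\ell$ is to add boundedly many marked cells, and edges among their half-edges and the $b_i$. From the formula for $W$, this multiplies the weight of a balanced colouring, extended to the new cells, by
\begin{equation}\label{e:ratio}
(1+o(1))\prod_{\text{new cells}}\alpha^{s_v}(x_v)\prod_{\text{new edges}}w(x_a,x_b).
\end{equation}
For an arbitrary colouring the same holds with $1+o(1)$ replaced by a factor between $n^{-O(1)}$ and $n^{O(1)}$. Consequently, if a graph differs from a planted one by boundedly many gadgets, then with probability $1-n^{-\omega(1)}$ unbalanced colourings make up a fraction $n^{-\omega(1)}$ of its weight. A further gadget then changes $\log Z$ by $O(1)$, and it always changes it by $O(\log n)$. So all the changes in $\log Z$ considered below are uniformly integrable.

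For a free half-edge $b$, let $\eta_b$ be the law of $x_b$ under $\langle\cdot\rangle_\Gamma$, and let $\pi_\Gamma$ be the empirical distribution of these messages. Its mean tends to $\mu$ in probability.

\begin{lemma}\label{l:attach}
Let $(\Gamma,x)\sim P_n$ and fix colours $c_1,\ldots,c_\ell$. Choose distinct free half-edges $b_i$ uniformly subject to $x_{b_i}=c_i$, and attach a fixed gadget there to obtain $\Gamma'$. Up to errors tending to zero in probability, the following hold.
\begin{enumerate}[(i)]
\item Given $\Gamma$, the messages $\eta_{b_i}$ are independent, with laws $\eta(c_i)\pi_\Gamma(d\eta)/\mu(c_i)$.
\item The ratio $Z(\Gamma')/Z(\Gamma)$ is the sum, over the colourings of the new cells and the $b_i$, of \eqref{e:ratio} multiplied by $\prod_i\eta_{b_i}(x_{b_i})$. Under $\langle\cdot\rangle_{\Gamma'}$ these colourings have probabilities proportional to the summands.
\item In the weak topology, $\pi_{\Gamma'}=\pi_\Gamma$.
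\end{enumerate}
\end{lemma}

\begin{proof}
First choose free half-edges $b_1,\ldots,b_{\ell+1}$ uniformly, ignoring colours. Whp a positive proportion of the half-edges are free. So by \eqref{e:pin}, the chain rule and Pinsker's inequality, the joint law of their colours under $\langle\cdot\rangle_\Gamma$ is whp within $o(1)$ of $\bigotimes_i\eta_{b_i}$. For balanced $x$, prescribing the first $\ell$ colours multiplies the law of the $b_i$ by $(1+o(1))\prod_{i\leq\ell}\one[x_{b_i}=c_i]/\mu(c_i)$. This factor is bounded, so the approximate independence persists. Averaging the factor over $x$ gives (i), and \eqref{e:ratio} gives (ii). The gadget reweights $\langle\cdot\rangle_\Gamma$ by a function of $x_{b_1},\ldots,x_{b_\ell}$ which is bounded above and below. It therefore changes $\eta_{b_{\ell+1}}$ by $o(1)$, which gives (iii).
\end{proof}

We also need to remove gadgets. Explore a bounded number of levels from a given cell or from a uniformly random free half-edge, and delete the cells found together with their edges. Under the null law, given $\theta$, the shape found is asymptotically that in the thinned tree. Given the shape, the remainder is within $o(1)$ in total variation of a null graph, and the points of attachment are uniformly random free half-edges. Multiplying by $W$ and using \eqref{e:ratio}, we see that $P_n$ is within $o(1)$ in total variation of the following construction:
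\begin{equation}\label{e:detach}
\parbox{0.85\textwidth}{Given $\theta$, generate the explored part, and the colours of its outside partners, from the thinned tree. Attach it to an independent planted graph on the remaining cells, at uniformly random free half-edges of these colours.}
\end{equation}

\medskip\noindent\emph{The increment.}
Pass to a sequence of values of $n$ which attains the upper limit in \eqref{e:incr}, and along which $(\theta,\pi_\Gamma)$ converges in distribution to a random pair $(\theta,\pi)$.

Take $(\Gamma^+,x)\sim P_{n+1}$, with $M+M'$ edges, where $M\sim\operatorname{Bin}(Dn/2,t)$ and $M'\sim\operatorname{Bin}(D/2,t)$. Let $\Gamma^-$ be obtained by deleting cell $n+1$ and its edges. Let $\Gamma^\circ$ be obtained by deleting this cell but moving each edge end in it to a uniformly random free half-edge of the same colour. Given the colours of the cells and of the edges, the ends of each colour are placed by a uniform injection, both before and after this move. Hence deleting the last $M'$ edges of $\Gamma^\circ$ gives a graph $\Gamma$ with law $P_n$, up to an exponentially small error. This error is negligible since $|\log Z|=O(n\log n)$. Thus
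\[
K_{n+1}-K_n=\E\log\frac{Z(\Gamma^+)}{Z(\Gamma^-)}-\E\log\frac{Z(\Gamma^\circ)}{Z(\Gamma^-)}+\E\log\frac{Z(\Gamma^\circ)}{Z(\Gamma)}+o(1).
\]

By \eqref{e:detach} and the construction, Lemma \ref{l:attach} applies to all three ratios. In particular the four graphs have asymptotically the same empirical distribution of messages. The first term tends to $\E B_{\rm cell}$, the expectation being over $(\theta,\pi)$. In the second, each port of cell $n+1$ contributes an edge with probability $t$, and the colours of this edge, averaged over the ports, have law $\nu$. So this expectation tends to $tD\,\E B_{\rm edge}$. The third tends to $\frac{tD}2\E B_{\rm edge}$. Therefore
\begin{equation}\label{e:bethe}
K_{n+1}-K_n\to\E\left(B_{\rm cell}-\tfrac{tD}2B_{\rm edge}\right).
\end{equation}

The same coupling shows that, for each fixed $j$, the pair $(\theta,\pi_\Gamma)$ has the same limit under $P_{n-j}$ as under $P_n$. Now explore $k$ levels from a uniformly random free half-edge $a$. By \eqref{e:detach} and Lemma \ref{l:attach}, the $k$-shape and the law of its colours under $\langle\cdot\rangle_\Gamma$ converge, jointly with $(\theta,\pi_\Gamma)$, to the outcome of the $k$th experiment for $(\theta,\pi)$. Given $\Gamma$, the message $\eta_a$ has law $\pi_\Gamma$, so the case $k=1$ shows that $\pi$ is almost surely a fixed point. Applying \eqref{e:pin} with $j=0$ to the cells in the first $k$ levels shows that $\E(\Xi_1+\cdots+\Xi_k)$ is bounded independently of $k$. So $\pi$ is almost surely stable. The right side of \eqref{e:bethe} is therefore at most $\kappa(\m)+\theta_0H(\alpha)$, which proves \eqref{e:incr}. \qed

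\section{The supercritical regime: Proofs of Corollary \ref{c:lg} and Theorem \ref{t:super}}\label{s:super}
Fix positive integers $d_1,\ldots,d_\ell$ with even sum $D$. Split each cell of a uniform configuration, according to its ports, into vertices of these degrees. This gives a configuration model $G$ on $\ell n$ vertices, which we call \emph{periodic}.

\begin{lemma}\label{l:local}
Let $G$ be periodic, and consider labellings of its vertices and edges by a fixed finite set. If $\psi$ is a Lipschitz function of the empirical distribution of labelled $r$-balls, then the minimum of $\psi$ over all labellings converges in probability to a constant.
\end{lemma}

\begin{proof}
Whp all but $o(n)$ balls are trees, so we may read them in the universal cover. Given a labelling, colour each half-edge with the first $r+1$ levels of its own labelled branch and of its partner's. Then $\psi$ is a function of $\alpha_x$, and we extend it to a Lipschitz function on all distributions. A colouring arises from a labelling exactly when it passes a consistency check at each cell and each edge. If it fails $j$ checks, then the labels at the roots of the branches give a valid colouring which differs from it in $O(j)$ places. So adding a large constant times $j/n$ to $\psi$, and minimising over all colourings, gives the same minimum. Since $j/n$ is linear in $(\alpha_x,\nu_{G,x})$, Theorem \ref{t:general} applies.
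\end{proof}

\begin{proof}[Proof of Corollary \ref{c:lg}]
The $d$-regular configuration model is periodic, with one vertex per cell if $d$ is even and two if $d$ is odd. By Lemma \ref{l:local}, the distance from any given distribution to the set of empirical distributions of $k$-coloured $r$-balls converges in probability. By Lemma \ref{l:config}\ref{i:conc} and \ref{i:simple} and the Borel--Cantelli lemma, it converges almost surely for simple random regular graphs. Convergence of these distance functions on a countable dense set implies uniform convergence, and hence Hausdorff convergence of the sets. For the minimum bisection, apply the same argument to the size of a cut plus $d$ times the difference between the sizes of its sides.
\end{proof}

Next we show that decompositions of bounded size nearly determine the widths.

\begin{lemma}\label{l:widths}
If $G$ is periodic, then $\tw(G)/n$, $\bw(G)/n$ and $\mmw(G)/n$ converge in probability to constants.
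\end{lemma}

\begin{proof}
Fix $\delta>0$. Consider a tree of maximum degree three with $O(n)$ distinguished nodes. For large $n$ it can be split into $O(1/\delta)$ subtrees, each containing at most $\delta n$ distinguished nodes and adjacent to at most three others. Indeed, root it at a leaf and repeatedly cut off a lowest subtree with at least $\delta n/3$ distinguished nodes. Then, while some piece has at least four outgoing edges, split it so that at least two of them lie on each side. This takes $O(1/\delta)$ further steps.

For a fixed tree $T$, label the vertices of $G$ by non-empty subtrees of $T$. Define the \emph{cost} as the size of a largest bag plus the number of edges whose ends have disjoint labels. The cost is at least $\tw(G)$, since one end of each such edge can be added to every bag. Conversely, take an optimal tree-decomposition whose tree is rooted, has maximum degree three, and has each node as the top of at most one vertex's subtree. Distinguish these top nodes, split the tree as above, and contract the pieces. Each new bag consists of the old bag at the top of its piece and at most $\delta n$ other vertices. So $\tw(G)$ is within $\delta n+1$ of the least cost over the finitely many trees with $O(1/\delta)$ nodes. By Lemma \ref{l:local} this least cost, divided by $n$, converges. Now let $\delta\to0$.

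The other two parameters are widths of functions $f$ which change by at most two when one element of $X$ changes side. For a tree $T$ of maximum degree three, label $X$ by the nodes of $T$. Define the cost as the largest value of $f$ at an edge of $T$, plus twice the size of a largest label class. The width is at most the cost: subdivide an edge next to each node, and hang the elements of its class there as leaves. Conversely, splitting and contracting an optimal tree, with its leaves distinguished, gives a tree with $O(1/\delta)$ nodes and cost at most the width plus $2\delta n$.

For branch-width the cost has the form required in Lemma \ref{l:local}, the $o(n)$ loops and multiple edges being negligible. For maximum matching width, K\H{o}nig's theorem says that $f$ is the minimum, over vertex sets $Y$, of $|Y|$ plus the number of crossing edges which miss $Y$. We record one such set for each edge of $T$ in the vertex labels, and Lemma \ref{l:local} applies again.
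\end{proof}

To handle rank-width we show that cancellation over $\mathbb F_2$ is negligible in all cuts at once. Perturbing a matrix by a few random sparse vectors, as we do below, is an idea from the study of ranks of sparse random matrices; see \cite{CEGHR}.

\begin{lemma}\label{l:rank}
If $G$ is periodic, then whp $\rw(G)=\mmw(G)-o(n)$.
\end{lemma}

\begin{proof}
Let $V=V(G)$. Whp $G$ has $o(n)$ multiple edges, so we may use its adjacency matrix modulo two and consider only matchings which avoid multiple edges. Fix $\delta>0$. It suffices to show that whp there is no such matching $u_1v_1,\ldots,u_mv_m$, with $u_1<\cdots<u_m$, for which the submatrix with rows $u_i$ and columns $v_i$ has rank at most $m-\delta n$. Suppose that there is one.

Given \emph{auxiliary} vectors $c^1,\ldots,c^k\in\mathbb F_2^V$, let $B_i$ have rows $u_1,\ldots,u_i$, with the auxiliary vectors as its first $k$ columns, followed by the columns $v_1,\ldots,v_i$. Say that $r\in\mathbb F_2^V$ is \emph{spanned} by $B_i$ if $(0,\ldots,0,r(v_1),\ldots,r(v_i))$ lies in its row space. A pair $(r,c)$ is \emph{critical} for $B_i$ if $r$ is spanned, but is no longer spanned when $c$ is added as a further auxiliary vector.

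Let $\lambda$ be the law of a sum of $j$ independent uniform unit vectors of $\mathbb F_2^V$, where $j$ is uniform on $\{0,\ldots,D\}$. Let $p_i$ be the $\lambda\otimes\lambda$-measure of the pairs which are critical for $B_{i-1}$. If $r,c^1,c^2,\ldots$ are independent with law $\lambda$, then the probability that $r$ is spanned by $B_{i-1}$ decreases with $k$, and its successive decrements are the expectations of $p_i$. So for any constant $K$ there are $k<K$ and auxiliary vectors, each with at most $D$ non-zero entries, such that $\sum_ip_i\leq|V|/K$.

Call a half-edge \emph{backward} if it lies at $u_i$ and leads to some $v_j$, or lies at $v_i$ and leads to some $u_j$, with $j<i$. Let $r_i$ and $c_i$ be the sums of the unit vectors of the vertices reached by the backward half-edges at $u_i$ and at $v_i$, respectively. For at least $\delta n-K(D+1)$ indices $i$, the auxiliary vectors vanish at $u_i$ and $\rank B_i=\rank B_{i-1}$. For such $i$, with the vectors suitably restricted,
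\[
B_i=\begin{pmatrix}B_{i-1}&c_i\\(0,r_i)&1\end{pmatrix}.
\]
Here $c_i$ lies in the column space of $B_{i-1}$ and the last row is a combination of the others. So $r_i$ is spanned by $B_{i-1}$, and every combination of its rows which gives $(0,r_i)$ has inner product one with $c_i$. Thus $(r_i,c_i)$ is critical for $B_{i-1}$.

We take a union bound over the auxiliary vectors, the set of half-edges at the $u_i$ used by the matching, and the set of backward half-edges. There are at most $4^{Dn}n^{O(K)}$ choices. Given these, expose the matching and then the partners of the backward half-edges in order of $i$, stopping if the choices are contradicted. The matrix $B_{i-1}$, formed from the exposed edges, is known before step $i$. While at least $\delta n/4$ half-edges are unexposed, each partner lies at any given vertex with probability $O(1/n)$. So step $i$ is critical with conditional probability at most $Lp_i$, where $L$ does not depend on $K$. At most $\delta n/4$ later steps expose anything, and a step which exposes nothing is not critical.

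Hence at least $\delta n/2$ of the earlier steps are critical, although $\sum_ip_i\leq|V|/K$. If $Y_j$ counts the critical steps among the first $j$ of these, then $K^{Y_j}\exp(-KL\sum_{i\leq j}p_i)$ is a supermartingale. So this event has probability at most $e^{L|V|}K^{-\delta n/2}$, which beats the union bound when $K$ is large.
\end{proof}

\begin{theorem}\label{t:degrees}
Let $G$ be a configuration model on $n$ vertices, $n_k$ of which have degree $k$. Suppose that $\sum_kk|n_k/n-\lambda_k|\to0$, where $0<\sum_kk\lambda_k<\infty$. Then $\tw(G)/n$, $\bw(G)/n$ and $\rw(G)/n$ converge in probability to constants depending only on $(\lambda_k)$.
\end{theorem}

\begin{proof}
Isolated vertices may be ignored. Given $\delta>0$, choose finitely supported rational $(\lambda'_k)$ with $\sum_kk|\lambda_k-\lambda_k'|<\delta$. By Lemma \ref{l:config}\ref{i:couple}, $G$ can be coupled with a periodic model having $\lambda_k'n+O(1)$ vertices of each degree $k\geq1$, so that the two differ in $O(\delta n)$ edges. Their widths then differ by $O(\delta n)$. Apply Lemmas \ref{l:widths} and \ref{l:rank} and let $\delta\to0$.
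\end{proof}

\begin{proof}[Proof of Theorem \ref{t:super}]
The degrees of $G\left(n,\frac dn\right)$ satisfy the hypothesis of Theorem \ref{t:degrees} in probability, with $(\lambda_k)$ Poisson of mean $d$, and whp their squares sum to $O(n)$. Given its degrees the graph is uniform, so Lemma \ref{l:config}\ref{i:simple} shows that $\tau(d)$ and $\rho(d)$ exist. They are positive by \cite{LLO}.

The last assertion follows from Theorem \ref{t:weak}, which is proved independently in the next section. Suppose that $\epsilon_j\downarrow0$ and $|\tau(1+\epsilon_j)/\epsilon_j^3-c_t|\geq\delta$ for all $j$. Choose increasing $n_j\geq j/\epsilon_j^3$ such that, with probability at least $\frac12$, the tree-width of $G(n_j,(1+\epsilon_j)/n_j)$ is within $\delta\epsilon_j^3n_j/2$ of $\tau(1+\epsilon_j)n_j$. Setting $\epsilon(n)=\epsilon_j$ for $n_j\leq n<n_{j+1}$ contradicts Theorem \ref{t:weak}. The argument for $\rho$ is the same.
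\end{proof}

\section{The weakly supercritical regime: Proof of Theorem \ref{t:weak}}\label{s:weak}
The \emph{$2$-core} of a graph is its largest subgraph of minimum degree at least two. Its \emph{kernel} is the multigraph obtained from the $2$-core by removing cycle components and suppressing vertices of degree two. We use the following estimates of {\L}uczak.

\begin{lemma}[{\cite{Luczak}; see \cite[Lemma 4.2]{DEK}}]\label{l:core}
Let $p$ be as in Theorem \ref{t:weak}, and let $D_i$ count the vertices of degree $i$ in the $2$-core of $G(n,p)$. Then whp
\[
D_2=\Omega(\epsilon^2n),\quad D_3=\left(\tfrac43+o(1)\right)\epsilon^3n,\quad\sum_{i\geq4}iD_i=o(\epsilon^3n),\quad\sum_ii^2D_i=O\Big(\sum_iiD_i\Big).
\]
\end{lemma}

The cited statement concerns the largest component. Whp all other components are trees or unicyclic \cite[Chapter 5]{JLR}, so including them only increases $D_2$.

\begin{proof}[Proof of Theorem \ref{t:weak}]
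By Theorem \ref{t:degrees} and Lemma \ref{l:config}\ref{i:simple}, the ratios $\tw(G_m)/m$ and $\bw(G_m)/m$ converge in probability. Define $c_t$ and $c_r$ to be $\frac43$ times their limits.

Condition on the vertex set and the degrees of the $2$-core, assuming the conclusions of Lemma \ref{l:core}. The $2$-core is then a uniform simple graph with these degrees, so by Lemma \ref{l:config}\ref{i:simple} we may establish its likely properties in the configuration model. There, by symmetry, the kernel $K$ is the configuration model on the vertices of degree at least three. Theorem \ref{t:degrees} applies to it with $\lambda_3=1$. Hence whp
\[
\tw(K)=(c_t+o(1))\epsilon^3n\qquad\text{and}\qquad\bw(K)=(c_r+o(1))\epsilon^3n.
\]
Also, the expected number of edges of the $2$-core joining two vertices of $K$ is $O\big((\epsilon^3n)^2/(\epsilon^2n)\big)$, so whp there are $o(\epsilon^3n)$ of them.

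The graph $G(n,p)$ arises from $K$ by subdividing edges and adding cycle components, isolated vertices and pendant trees. Together these operations change tree-width and branch-width by at most two. This proves the statement about tree-width, and by Theorem \ref{t:oum} it gives $\rw(G(n,p))\leq\bw(K)+2$.

For the matching lower bound, delete from the $2$-core the $o(\epsilon^3n)$ edges joining two vertices of $K$. Let $K'$ be the underlying simple graph of what remains of $K$. The remaining part of the $2$-core contains an induced subdivision of $K'$ in which every edge is subdivided at least once. The $2$-core is an induced subgraph of $G(n,p)$, and rank-width does not increase on taking induced subgraphs or undoing subdivisions \cite[Section 2]{DEK}. So Theorem \ref{t:oum} gives
\[
\rw(G(n,p))\geq\bw(K')-1-o(\epsilon^3n)=\bw(K)-o(\epsilon^3n).
\]
Finally, $c_t$ and $c_r$ are positive by Theorem \ref{t:DEK}.
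\end{proof}

\section{Discussion}\label{s:disc}
Formula \eqref{e:formula} and the reductions of Section \ref{s:super} describe $c_t$ and $c_r$ without reference to finite random graphs, but we do not know how to evaluate this description. The inequalities between branch-width and tree-width of Robertson and Seymour \cite{RS} give $c_r\leq c_t\leq\frac32c_r$. Gaspers \cite{Gaspers} recently showed that every cubic graph on $m$ vertices has path-width at most $\left(\frac3{4\pi}\arccos\frac56+o(1)\right)m$. With Theorem \ref{t:weak} this gives $c_t\leq\frac1\pi\arccos\frac56<0.187$.

\begin{question}
What are the values of $c_t$ and $c_r$? Is $c_r<c_t$? Does $\frac34c_t$ equal the limiting minimum bisection density of random cubic graphs?
\end{question}

Our proof passes to subsequences several times and gives no bound on the error terms.

\begin{question}
How quickly does $\E\tw\left(G\left(n,\frac dn\right)\right)/n$ converge to $\tau(d)$?
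\end{question}

\end{document}
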